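\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Oo}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\zz}{\langle z\rangle}
\renewcommand{\div}{\operatorname{div}}

\title[Surface diffusion from a lattice gas]{Surface diffusion as the scaling limit of a low temperature lattice gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the surface diffusion equation, in every dimension, from the Kawasaki dynamics of a lattice gas with a Kac interaction of range $\eps$. The derivation is a single scaling limit from well prepared data, and it holds for as long as the limit flow is smooth. The temperature threshold is sharp. Among inverse temperatures $\beta=\eps^{-o(1)}$, surface diffusion is obtained when $\beta e^{-\beta/2}\ll\eps$, while for $\beta e^{-\beta/2}\sim\eps$ the limit is Mullins' law with both surface and bulk diffusion. The same holds for the nonlocal Cahn--Hilliard equation with degenerate mobility.
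\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the microscopic origin of the surface diffusion equation
\begin{equation}\label{eq:SD}
V_t=\Delta_{\pa E_t}H_{E_t}\qquad\text{on }\pa E_t .
\end{equation}
Here $V_t$ is the velocity of $\pa E_t$ in the direction of the outer normal $\nu$, and $H_{E_t}$ is the sum of the principal curvatures, positive on spheres. Mullins \cite{Mu1} arrived at \eqref{eq:SD} from the picture of atoms hopping along the surface of a solid, combined with phenomenological laws for their chemical potential and flux. In \cite{Mu2} he compared this mechanism with transport through the bulk.

Smooth initial sets evolve smoothly for a short time \cite{EMS}, and the evolution may end in a pinch-off \cite{Wh}. Cicalese, Fusco, Julin and Kubin \cite{CFJK} proved that in $\R^3$ the smooth flow is the limit of a constrained version of the variational scheme of Cahn and Taylor \cite{CaTa}. That scheme is built from the geometric gradient structure of \eqref{eq:SD}. It is a different matter to obtain the equation from a model that contains neither interfaces nor curvature. Cahn, Elliott and Novick-Cohen \cite{CEN} did this by formal asymptotics for a Cahn--Hilliard equation with degenerate mobility at low temperature, and the absence of a proof is pointed out in \cite{CFJK}. The formal analysis in \cite{LMS} shows that a degenerate mobility alone need not suppress bulk diffusion.

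In this paper we start from the atoms, in the spirit of the programme described in \cite{Sp}. Let $n\ge2$ and $\T^n=\R^n/\mathbb Z^n$. Fix a radial function $J\in C_c^\infty(B_1)$ with $J\ge0$, $J(0)>0$ and $\int J=1$, and set $J_\eps=\eps^{-n}J(\cdot/\eps)$. On the lattice $\T_N=(N^{-1}\mathbb Z/\mathbb Z)^n$ a configuration $\eta\in\{0,1\}^{\T_N}$ has energy
\[
\mathbb H(\eta)=-\frac1{2N^n}\sum_{x,y}J_\eps(x-y)\eta_x\eta_y .
\]
The Kawasaki dynamics at inverse temperature $\beta$ is the Markov process $\eta(t)$ with generator
\begin{equation}\label{eq:gen}
\mathbb L F(\eta)=\frac{N^2}{\eps^2}\sum_{\mathsf b}e^{-\frac\beta2(\mathbb H(\eta^{\mathsf b})-\mathbb H(\eta))}\big(F(\eta^{\mathsf b})-F(\eta)\big).
\end{equation}
The sum is over unordered nearest neighbour bonds, and $\eta^{\mathsf b}$ is obtained by exchanging the values of $\eta$ at the ends of $\mathsf b$. The process conserves the number of particles and is reversible for the Gibbs measure. Giacomin and Lebowitz \cite{GL1} proved that, for fixed $\eps$ and $\beta$, its hydrodynamic limit is the nonlocal Cahn--Hilliard equation
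\begin{equation}\label{eq:GL}
\pa_t\rho=\mathcal A(\rho):=\eps^{-2}\big(\Delta\rho-\beta\div(\rho(1-\rho)\nabla J_\eps*\rho)\big).
\end{equation}

We let the temperature go to zero with $\eps$. We assume that $\beta=\beta(\eps)\ge1$ and
\begin{equation}\label{eq:beta}
\frac{\beta e^{-\beta/2}}{\eps}\to\kappa\in[0,\infty),\qquad \frac{\log\beta}{\log(1/\eps)}\to0 .
\end{equation}
For instance $\beta=c\log(1/\eps)$ is allowed, with $\kappa=0$, for every $c>2$. The limit law is
\begin{equation}\label{eq:law}
V_t=\sigma\Big(\frac1{j_0}\Delta_{\pa E_t}H_{E_t}+\kappa\,[\pa_\nu\hat H_{E_t}]\Big),
\end{equation}
where
\[
j_0=\int_{\R^{n-1}}J(\zeta',0)\,d\zeta',\qquad \sigma=\frac12\int_{\R^{n-1}}\zeta_1^2J(\zeta',0)\,d\zeta' .
\]
Here $\hat h$ denotes the harmonic extension of $h$ to both sides of the interface, and the jump $[\,\cdot\,]$ is the outer trace minus the inner one. For $\kappa=0$ this is \eqref{eq:SD}, up to a constant rescaling of time. Our main result is the following.

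\begin{theorem}\label{thm:1}
Assume \eqref{eq:beta}, and let $(E_t)_{t\in[0,T]}$ be a smooth solution of \eqref{eq:law} in $\T^n$. There exist $K=K(n)$ and smooth functions $\rho_0^\eps:\T^n\to(0,1)$, with $\|\rho_0^\eps-1_{E_0}\|_{L^1}\le C\eps$, having the following property. If $N\ge\eps^{-K}$ and the variables $\eta_x(0)$ are independent with mean $\rho_0^\eps(x)$, then as $\eps\to0$
\[
\sup_{t\in[0,T]}\frac1{N^n}\#\big\{x\in\T_N:\ \eta_x(t)\ne1_{E_t}(x)\big\}\to0\qquad\text{in probability}.
\]
\end{theorem}

In particular the condition $\beta e^{-\beta/2}=o(\eps)$ for surface diffusion cannot be relaxed to $O(\eps)$. Indeed, two disjoint balls of different radii are stationary for \eqref{eq:SD}, but not for \eqref{eq:law} with $\kappa>0$. The crossover takes place at $\beta=2\log(1/\eps)+2\log\log(1/\eps)+O(1)$. The proof also gives the sharp interface limit of \eqref{eq:GL}.

\begin{theorem}\label{thm:2}
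Let $\beta$, $(E_t)$, $K$ and $\rho_0^\eps$ be as in Theorem \ref{thm:1}. Let $\rho^\eps\in C([0,T];L^2)\cap L^2(0,T;H^1)$ solve \eqref{eq:GL}, with $0\le\rho^\eps\le1$ and $\|\rho^\eps(0)-\rho_0^\eps\|_{L^2}\le\eps^K$. Then $\sup_{t\le T}\|\rho^\eps(t)-1_{E_t}\|_{L^1}\to0$.
\end{theorem}

We are not aware of an earlier rigorous derivation of \eqref{eq:SD} for closed hypersurfaces, either from a particle system or from \eqref{eq:GL}. The closest works are formal. At fixed temperature, Giacomin and Lebowitz \cite{GL2} obtained the Stefan and Mullins--Sekerka problems from \eqref{eq:GL}. For a chemotaxis model of the form \eqref{eq:GL} with a fixed kernel, Burger, Dolak-Struss and Schmeiser \cite{BDS} found a nonlocal surface diffusion law in the limit of small diffusivity. On the rigorous side, Kac models without a conservation law lead to mean curvature flow \cite{DOPT1,KS}, and the Cahn--Hilliard equation with constant mobility leads to the Mullins--Sekerka flow \cite{ABC}. In a different scaling, \eqref{eq:GL} converges to a local degenerate Cahn--Hilliard equation \cite{ES}. As in \cite{ABC}, our initial data are well prepared, and we make no claim beyond the first singularity.

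\subsection{Overview of the proof of Theorem \ref{thm:1}}
In the time scale of \eqref{eq:GL} the conductivity of the gas is $a=\eps^{-1}\beta\rho(1-\rho)$. Its integral across the transition layer tends to $1/j_0$, while in the bulk $a\approx\beta e^{-\beta/2}/\eps$. This explains \eqref{eq:beta} and \eqref{eq:law}.

We combine approximate solutions of high order with a linear stability estimate, a strategy due to de Mottoni and Schatzman \cite{DMS} and Alikakos, Bates and Chen \cite{ABC}. In Section 3 the approximate solutions are built by successive corrections of the interface, as in \cite{CCO}. We work in a class of functions defined by bounds, so that no matching of expansions is needed.

The main difficulty is the linear estimate. The conductivity varies by a factor of order $e^{\beta/2}$ within a distance $\eps$, and it depends on the solution. The energy inequality that we prove in Section 4 has the form $-\E'+Y^2\le\eps^{-o(1)}\E$, and Gr\"onwall's lemma would give nothing useful from it. We observe instead that the dissipation $Y^2$ absorbs the right-hand side, except for the modes of frequency at most $\eps^{-o(1)}$ along the interface. These modes are controlled by duality with differences of approximate solutions. The linearized evolution is therefore bounded by a fixed power of $1/\eps$.

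In Section 5 we deduce that the approximate solutions are stable under polynomially small forcing. A quantitative form of the entropy method of \cite{GPV} shows that the smoothed particle density solves \eqref{eq:GL} with such a forcing.

\section{Preliminaries}

\subsection{Notation}
Throughout, $\eps$ is small. The constants $c,C$ do not depend on $\eps$, and an exponent in a bound $\eps^{-C}$ depends only on $n$, unless stated otherwise. The letter $\Theta$ denotes a quantity $\Theta\ge1$ with $\log\Theta=o(\log(1/\eps))$, which may change from line to line. Thus $\beta\le\Theta$.

Let $p(\lambda)=(1+e^{-\beta\lambda})^{-1}$, so that $p'=\beta p(1-p)$. If $\rho=p(\lambda)$, then
\begin{equation}\label{eq:form}
\mathcal A(\rho)=\div\big(\eps^{-1}p'(\lambda)\nabla M\big),\qquad\text{where }\ \eps M=\lambda-J_\eps*(\rho-\tfrac12).
\end{equation}
We set
\[
j(z)=\int_{\R^{n-1}}J(\zeta',z)\,d\zeta',\qquad j_2(z)=\frac12\int_{\R^{n-1}}\zeta_1^2J(\zeta',z)\,d\zeta',
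\]
and fix $z_0\in(0,1)$ such that $J\ge J(0)/2$ on $\overline B_{4z_0}$.

\subsection{Preliminary results}
We begin with the transition profile. For fixed $\beta$ it is well known \cite{DOPT2}, but we need estimates as $\beta\to\infty$.

\begin{lemma}\label{lem:profile}
For large $\beta$ there is a smooth, odd, nonincreasing solution of $\Lambda=j*(p(\Lambda)-\frac12)$ on $\R$. Set $D=p'(\Lambda)$, $q=D|\Lambda'|=-(p\circ\Lambda)'$ and $b=D(\infty)$. Then $D$ is even and nonincreasing in $|z|$, $|\Lambda'|=j*q$, and the following hold.
\begin{enumerate}
\item[(i)] $|\Lambda'|\ge c$ for $|z|\le z_0$, and $D\le\vartheta:=\beta e^{-c\beta}$ for $|z|\ge z_0$.
\item[(ii)] $|\Lambda^{(k)}|\le C_ke^{-|z|}$ for $k\ge1$, and $0\le D-b\le be^{-|z|}$ for $|z|\ge2$.
\item[(iii)] $b=\beta e^{-\beta/2}(1+o(1))$, $\int|z|(D-b)\to0$, and
\[
\bar q:=\int q\to1,\qquad m_\beta:=\int(D-b)\to\frac1{j_0},\qquad\sigma_\beta:=\frac1{\bar q}\int q\,(j_2*q)\to\sigma .
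\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_\infty(z)=-\int_0^zj$. Consider the odd nonincreasing functions $\Lambda$ in a small closed ball of $C^1_b(\R)$ around $\Lambda_\infty$. They satisfy $|\Lambda|\ge c\min(|z|,z_0)$, so $|p(\Lambda)-1_{z<0}|\le e^{-c\beta\min(|z|,z_0)}$. Hence $j*(p(\Lambda)-\frac12)$ is odd, nonincreasing, and within $C_k/\beta$ of $\Lambda_\infty$ in $C^k_b$. The Schauder--Tychonoff theorem in $C^1_{\rm loc}$ gives a solution, and (i) follows.

For $|z|\ge2$ the identity $|\Lambda'|=j*(D|\Lambda'|)$ gives $|\Lambda'(z)|\le\vartheta\sup_{|z'|\ge|z|-1}|\Lambda'|$. By iteration $|\Lambda'|\le C\vartheta e^{-|z|}$ there. Since $\Lambda^{(k)}=-j^{(k-1)}*q$ and $|(\log p')'|\le\beta$, we get (ii). Finally $\Lambda(\infty)=p(\Lambda(\infty))-\frac12=-\frac12+O(e^{-c\beta})$, the measure $q\,dz$ concentrates at $0$, and $D=q/|\Lambda'|$ on $[-z_0,z_0]$. This gives (iii).
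\end{proof}

\begin{lemma}\label{lem:inverse}
Let $K_0w=j*((D-b)w)$. There is a linear operator $\mathcal G$ on $L^\infty(\R)$ such that $|(\mathcal Gh)^{(k)}|\le C_ke^{-|z|}\|h\|_\infty$ for $k\ge0$, and
\[
(I-K_0)(h+\mathcal Gh)=h-c_h\,j,\qquad|c_h|\le C\Big(\Big|\int qh\Big|+b\|h\|_\infty\Big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:profile}, $K_0$ converges in the operator norm of $C^1_b$ to $\Pi w=w(0)j/j_0$. Thus $w=\mathcal Gh:=(I-K_0+\Pi)^{-1}K_0h$ is well defined and bounded. We have $w=K_0(h+w)-\Pi w$, which gives the decay and the equation, with $c_h=w(0)/j_0$. To bound $c_h$, multiply the equation by $q$ and use $\int q(I-K_0)g=b\int|\Lambda'|g$.
\end{proof}

Let $\Sigma=\pa E_0$, let $\gamma^*(\cdot,t):\Sigma\to\pa E_t$ be a smooth parametrization with $\gamma^*(\cdot,0)=\mathrm{id}$, and let $\nu^*$ be its normal. A small function $v$ on $\Sigma\times[0,T]$ defines hypersurfaces $\Gamma_t$ parametrized by $\gamma=\gamma^*+v\nu^*$. We denote their normal, normal velocity and mean curvature by $\nu,V,H$. We set $\kappa_\eps=b/\eps$, so that $\kappa_\eps\to\kappa$, and
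\[
\mathcal N(v)=V-\frac{\sigma_\beta}{\bar q}\big(m_\beta\Delta_\Gamma H+\kappa_\eps[\pa_\nu\hat H]\big).
\]

\begin{lemma}\label{lem:nearby}
There is a smooth $v^0=v^0_\eps$ with $v^0(\cdot,0)=0$ and $\mathcal N(v^0)=0$, and $v^0\to0$ in every $C^k$. Let $\mathcal L$ be the linearization of $\mathcal N$ at $v^0$. The problem $\mathcal Lv'=c$ on $[t_0,T]$, $v'(t_0)=\varphi$, has a smooth solution. Each of its $C^k$ norms is bounded by finitely many derivatives of $c$ and $\varphi$, uniformly in $\eps$ and $t_0$.
\end{lemma}

\begin{proof}
The operator $h\mapsto[\pa_\nu\hat h]$ has order one and depends smoothly on the hypersurface \cite{PS}. Hence $\mathcal L$ is the sum of $(\nu^*\cdot\nu)\pa_t+(\sigma_\beta m_\beta/\bar q)\Delta_\Gamma^2$ and an operator of order three in space. The linear statement follows from energy estimates in Sobolev spaces and from the equation. For large $l$, $\mathcal N$ is a smooth function of its two coefficients and of $v\in H^{l+1}_tL^2_x\cap L^2_tH^{4l+4}_x$, $v(0)=0$, with values in $H^l_tL^2_x\cap L^2_tH^{4l}_x$. For the limit values of the coefficients $v=0$ is a solution, and the linearization there is invertible. We conclude by the implicit function theorem and parabolic regularity.
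\end{proof}

\subsection{Useful formulas}
Let $(y,r)$ be normal coordinates around $\Sigma$ and let $r_0$ be small. By isotopy extension there are diffeomorphisms $X_t^*$ of $\T^n$, with $X_0^*=\mathrm{id}$, such that $X^*_t(y,r)=\gamma^*+r\nu^*$ for $|r|\le3r_0$. Adding a fixed cutoff times $v\nu^*+r(\nu-\nu^*)$, we obtain diffeomorphisms $X_t$ with
\[
X_t(y,r)=\gamma(y,t)+r\nu(y,t)\qquad\text{in the \emph{collar} }\{|r|\le2r_0\}.
\]
We identify functions with their pullbacks by $X_t$. In the collar $r$ is then the signed distance from $\Gamma_t$, and the metric has the form $dr^2+g_r$. We extend $r$ smoothly, with $|r|\ge2r_0$ outside the collar, and set
\[
z=\frac r\eps,\qquad\omega=(\eps^2+r^2)^{1/2}=\eps\zz,\qquad a_0=\frac{D(z)}\eps,\qquad W=\frac{D(z)+\kappa_\eps}{\omega}.
\]
By Lemma \ref{lem:profile} we have $\kappa_\eps\le a_0\le CW$, and $a_0\le2\kappa_\eps$ for $|z|\ge2$. Moreover $\int_{-2r_0}^{2r_0}a_0\,dr\le C$.

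We fix a cutoff $\chi(r)$, equal to $1$ for $|r|\le r_0/2$ and supported in $|r|<r_0$. The operators $K_0$, $\mathcal G$ and $\int q\,\cdot\,dz$ act along normal lines. Their arguments, and the values of $K_0$ and $\mathcal G$, are tacitly multiplied by $\chi$.

Consider the following vector fields $Z$: the derivative $\pa_t$ of the pullback, fixed smooth fields that are tangent to the level sets of $r$ in the collar, and $\omega$ times arbitrary fixed smooth fields. For a family of functions $f$ indexed by $\eps$ and a positive weight $g$, we write
\[
f=\Oo(g)\quad\text{if}\quad|Z_1\cdots Z_kf|\le\Theta g\quad\text{for all }k\ge0\text{ and all }Z_1,\dots,Z_k,
\]
where $\Theta$ may depend on the fields. For functions on $\Sigma$ this is a bound on all derivatives. A factor $\zz^{-\infty}$ in $g$ means that the statement holds with every negative power of $\zz$. For example, $a_0=\Oo(a_0)$, while $a_0-\kappa_\eps$ and $q/\eps$ are $\Oo(a_0\zz^{-\infty})$.

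For chemical potentials we also need a bound on the normal flux. We write
\[
M=\Oo_*(s)\quad\text{if}\quad M=\Oo(s)\ \text{ and, in the collar, }\ a_0\pa_rM=\Oo\big(s(D+\kappa_\eps)\big).
\]
In that case $\nabla M=\Oo(s)$, and the form of the metric gives
\begin{equation}\label{eq:divO}
\div(a_0\theta\nabla M)=\Oo(ss'W)\qquad\text{whenever }\theta=\Oo(s').
\end{equation}

A triple $(v,w,M)$ is \emph{admissible} if $v-v^0=\Oo(\eps)$, $w=\Oo(1)$ and $M=\Oo_*(1)$. With it we associate $\lambda=\Lambda(z)+\eps w$ and the residuals
\[
R_1=\eps^{-1}\big(\lambda-J_\eps*(p(\lambda)-\tfrac12)\big)-M,\qquad R_2=\pa_tp(\lambda)-\div\big(\eps^{-1}p'(\lambda)\nabla M\big),
\]
where all operations are performed in the physical variables. A quantity depending on the triple is called $\Oo_L(g)$ if it is $\Oo(g)$ and if, for $s\le\eps$, it changes by $\Oo(sg)$ when $(v,w,M)$ changes by $(\Oo(s),\Oo(s),\Oo_*(s))$.

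\begin{lemma}\label{lem:expand}
For admissible triples,
\begin{align*}
R_1&=(I-K_0)w+H\,(j_2*q)(z)-M+\Oo_L(\eps),\\
R_2&=Vq/\eps-\div(a_0\nabla M)+\Oo_L(\eps W).
\end{align*}
\end{lemma}

\begin{proof}
Let $P=p(\Lambda)-\frac12$. By Taylor's formula,
\[
p(\lambda)-\tfrac12=P(z)+\eps Dw+\Oo(\eps^2D),\qquad\eps^{-1}p'(\lambda)=a_0(1+\Oo(\eps)).
\]
In the collar, $r(x+\eps\zeta)/\eps=z+\zeta\cdot\nu+\frac\eps2\nabla^2r(x)\zeta\cdot\zeta+O(\eps^2)$ with a smooth remainder. Since $J$ is radial, $P'=-q$, $\nabla^2r\,\nu=0$ and $\Delta r=H+O(r)$, we get
\[
J_\eps*P(z)=\Lambda(z)-\eps H\,(j_2*q)(z)+\Oo(\eps^2).
\]
In the coordinates $(y,r)$, convolution has the form $f\mapsto\int\mathsf k(x,t,\zeta,\eps)f(x+\eps\zeta)\,d\zeta$. The kernel is smooth and compactly supported in $\zeta$, and at $\eps=0$ its integral over the tangential components of $\zeta$ is $j(\zeta_n)$. Since $\omega(x+\eps\zeta)$ is comparable to $\omega(x)$, convolution preserves the class $\Oo(1)$, and on this class it agrees with $j*$ up to $\Oo(\eps)$. As $b=O(\eps)$, we find $J_\eps*(Dw)=K_0w+\Oo(\eps)$. This also holds outside the collar, where $D=\Oo(\eps)$. The first formula follows.

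In the collar, the physical time derivative of $r$ is $-V(y,t)$. Hence that of $p(\Lambda(z))$ is $Vq/\eps$, while that of $p(\lambda)-p(\Lambda)=\Oo(\eps D)$ is $\Oo(\eps D/\omega)$. Together with \eqref{eq:divO} this proves the second formula.

All the remainders are integral Taylor remainders with coefficients depending smoothly on $v$ and its derivatives. Differentiating them along a segment of triples gives the $\Oo_L$ property.
\end{proof}

\section{Approximate solutions}

We first invert the operator $\div(a_0\nabla\,\cdot\,)$ up to a relative error $\eps$, uniformly as $\kappa_\eps\to0$.

\begin{lemma}\label{lem:elliptic}
Let $v-v^0=\Oo(\eps)$, $h=\Oo(s)$ on $\Sigma$ and $f=\Oo(sW)$. There exist $M=\Oo_*(s)$ with $M|_\Sigma=h$, and $c=\Oo(s)$ on $\Sigma$, such that
\[
\div(a_0\nabla M)=f+c\,\chi q/\eps+\Oo(\eps sW).
\]
If $f=0$ we may take $c=\bar q^{-1}(m_\beta\Delta_\Gamma h+\kappa_\eps[\pa_\nu\hat h])$. If moreover $h=\sigma_\beta H$, then the remainder is $\Oo_L(\eps W)$, and $M$ changes by $\Oo_*(s')$ when $v$ changes by $\Oo(s')$.
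\end{lemma}

\begin{proof}
Let $\chi_1(z)$ equal $1$ for $|z|\le2$ and vanish for $|z|\ge3$. Then $f_1=(1-\chi_1)f/\kappa_\eps=\Oo(s/\omega)$. Let $U$ solve $\Delta U=f_1$ on both sides of $\Sigma$, with $U=h$ on $\Sigma$. We claim that $U$ and $\nabla U$ are $\Oo(s)$ on each side. This is true for $U_1=\chi\int_0^r\int_0^{r'}f_1$, because $\int dr/\omega\le\Theta$. Moreover $\Delta(U-U_1)=\Oo(s)$. We commute this equation with $\pa_t$ and with tangential fields, and apply the $W^{2,p}$ estimate for the Dirichlet problem with $p>n$. This bounds the corresponding derivatives of $U-U_1$ in $C^1$. Higher normal derivatives are recovered from the equation, and the claim follows.

The function $M_1=U-\chi_1(U-h)$ is smooth and equals $h(y)$ for $|z|\le2$. Since $U-h=\Oo(s\omega)$, we have $M_1=\Oo_*(s)$. The error $e=\div(a_0\nabla M_1)-f$ equals $\div((a_0-\kappa_\eps)\nabla U)$ for $|z|\ge3$. Hence $e=\Oo(sW\zz^{-\infty})$. Choose $c=\Oo(s)$ such that $\chi(e-cq/\eps)$ has integral zero on every normal line, and let $F$ be its compactly supported primitive in $r$. Integrating from the nearer end and using the monotonicity of $D$, we get
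\[
F=\Oo\big(s(D+\kappa_\eps)\zz^{-\infty}\big).
\]
Therefore $M_2=\chi\int_0^rF/a_0$ is both $\Oo(\eps s)$ and $\Oo_*(s)$. Moreover $\div(a_0\nabla M_2)=\pa_rF+\Oo(\eps sW)$, since the remaining terms are $\Oo(s(D+\kappa_\eps)\zz^{-\infty})$ and $\Oo(\eps sa_0)$. We take $M=M_1-M_2$.

If $f=0$, then $U=\hat h$ and $e=\kappa_\eps\Delta M_1+\div((a_0-\kappa_\eps)\nabla M_1)$. The first term is supported in $|z|\le3$, and its integral in $r$ is $\kappa_\eps[\pa_\nu\hat h]+\Oo(\eps s)$. The integral of the second is $m_\beta\Delta_\Gamma h+\Oo(\eps s)$, because $\pa_rM_1=0$ for $|z|\le2$. This gives $c$, up to an error which we put in the remainder. The last statement follows from these explicit formulas, since $\hat h$ depends smoothly on $h$ and on the pulled back metric.
\end{proof}

\begin{proposition}\label{prop:approx}
For every integer $k\ge2$ there is an admissible triple with $v(\cdot,0)=0$, $R_1=\Oo(\eps^k)$ and $R_2=\Oo(\eps^kW)$.
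\end{proposition}

\begin{proof}
Given $v$, let $M[v]$ be the function of Lemma \ref{lem:elliptic} for $f=0$ and $h=\sigma_\beta H$. Set $h_1=M[v]-H\,j_2*q$ and $w[v]=h_1+\mathcal Gh_1$. Since $M[v]-\sigma_\beta H=\Oo(\omega)$, the definition of $\sigma_\beta$ gives $\int qh_1\,dz=\Oo_L(\eps)$. We look for triples
\[
(v,\ w[v]+\tilde w,\ M[v]+\tilde M),\qquad\tilde w=\Oo(\eps),\quad\tilde M=\Oo_*(\eps).
\]
By Lemmas \ref{lem:inverse}, \ref{lem:expand} and \ref{lem:elliptic}, their residuals are
\begin{equation}\label{eq:res}
\begin{split}
R_1&=(I-K_0)\tilde w-\tilde M+\Oo_L(\eps),\\
R_2&=\mathcal N(v)\chi q/\eps-\div(a_0\nabla\tilde M)+\Oo_L(\eps W).
\end{split}
\end{equation}
The choice $v=v^0$, $\tilde w=\tilde M=0$ gives $R_1=\Oo(\eps)$ and $R_2=\Oo(\eps W)$.

Suppose that $R_1=\Oo(s)$ and $R_2=\Oo(sW)$ with $s\le\eps$. Let $M'$ and $c$ be given by Lemma \ref{lem:elliptic} with $f=R_2$ and $h=\bar q^{-1}\int qR_1\,dz$. Then $h'=M'-R_1$ satisfies $\int qh'\,dz=\Oo(\eps s)$. We set $w'=h'+\mathcal Gh'$ and let $v'$ solve $\mathcal Lv'=c$, $v'(0)=0$. Both are $\Oo(s)$. We now add $(v',w',M')$ to $(v,\tilde w,\tilde M)$. Since $v-v^0=\Oo(\eps)$, we have $\mathcal N(v+v')-\mathcal N(v)=c+\Oo(\eps s)$. The metric changes by $\Oo(s)$ and keeps the form $dr^2+g_r$, so its effect on $\div(a_0\nabla(\tilde M+M'))$ is $\Oo(\eps sW)$. By \eqref{eq:res} the new residuals are $\Oo(\eps s)$ and $\Oo(\eps sW)$. We conclude by induction.
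\end{proof}

From now on we fix such a triple, with $k$ large depending only on $n$, and set
\[
\rho_A=p(\lambda),\qquad M_A=M+R_1,\qquad a=\eps^{-1}p'(\lambda),\qquad\rho_0^\eps=\rho_A(\cdot,0).
\]
Then $M_A=\Oo_*(1)$ and $a=a_0(1+\Oo(\eps))$. By \eqref{eq:form}, $\pa_t\rho_A-\mathcal A(\rho_A)=R_2-\div(a\nabla R_1)$. Hence, using also Lemmas \ref{lem:profile} and \ref{lem:nearby},
\begin{equation}\label{eq:rhoA}
|\pa_t\rho_A-\mathcal A(\rho_A)|\le\eps^{k-4},\quad\|\rho_0^\eps-1_{E_0}\|_{L^1}\le C\eps,\quad\sup_t\|\rho_A(t)-1_{E_t}\|_{L^1}\to0 .
\end{equation}
None of the exponents $C$ below depends on $k$.

Let $L$ be the linearization of $\mathcal A$ at $\rho_A$. The same construction provides approximate solutions of the linearized equation.

\begin{lemma}\label{lem:linapprox}
Let $m\ge3$ and $k\ge2m+4$. Let $t_0\in[0,T)$ and let $\varphi=\Oo(1)$ be a function on $\Gamma_{t_0}$; both may depend on $\eps$. There is a smooth $u$ on $\T^n\times[t_0,T]$ such that
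\[
|u|\le\eps^{-2},\qquad|\pa_tu-Lu|\le\eps^{m-C},\qquad\big|u(t_0)-\varphi\chi q/\eps\big|\le\Theta\eps a,
\]
where $C$ does not depend on $m$.
\end{lemma}

\begin{proof}
Let $s=\eps^m$. Starting from our triple, perform the inductive step of Proposition \ref{prop:approx} on $[t_0,T]$ with this $s$, but with $v'(t_0)=s\varphi/(\nu^*\cdot\nu)$. Then continue the induction with zero data at $t_0$, up to order $2m+4$. The resulting triple differs from the original one by $(\Oo(s),\Oo(s),\Oo_*(s))$. Let $\rho^\sharp=p(\lambda^\sharp)$ be its density and $u=(\rho^\sharp-\rho_A)/s$, in the physical variables. Then $|u|\le\Theta\eps^{-1}$ and $|\nabla u|\le\Theta\eps^{-2}$. Both densities solve \eqref{eq:GL} up to an error $s^2$, and $|\mathcal A(\rho_A+su)-\mathcal A(\rho_A)-sLu|\le s^2\eps^{-C}$. This gives the second estimate.

At time $t_0$ the signed distance has changed by $-s\varphi+O(\Theta s^2)$ near $\Gamma_{t_0}$, and $\eps w$ has changed by $O(\Theta s)$. Hence $\lambda^\sharp-\lambda=s(\varphi\chi|\Lambda'|/\eps+O(\Theta))$. Since $p'(\lambda)=\eps a$ and $a_0|\Lambda'|=q/\eps$, the last estimate follows.
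\end{proof}

\section{Estimates for the linearized flow}

In this section we use the physical variables, and $(y,r)$ are normal coordinates around $\Gamma=\Gamma_t$. We set
\[
\|f\|^2=\int_{\T^n}af^2,\qquad\K f=\eps J_\eps*(af),\qquad Q(f)=\eps^{-2}\int_{\T^n}af(f-\K f).
\]
The operator $\K$ is symmetric for this norm and preserves positivity. Let $\mathcal C=\{|z|\le z_0\}$. By Lemma \ref{lem:profile},
\begin{equation}\label{eq:K}
\K1\le C,\qquad\K1_{\mathcal C^c}\le2\vartheta,\qquad c\le\int_{|z|\le z_0}a\,dr\le C .
\end{equation}

\subsection{The spectral estimate}
The form $Q$ is the second variation of the free energy. We show that it controls one derivative along the interface and, with a large constant, the part of $f$ that does not correspond to a displacement of the interface. The proof uses a ground state transform, as in the one-dimensional theory \cite{DOP}.

\begin{lemma}\label{lem:spectral}
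There is $\Theta_0=\eps^{-o(1)}$ such that $Y(f)^2:=Q(f)+\Theta_0\|f\|^2\ge\|f\|^2$ for all $f$. Moreover, we may write
\begin{equation}\label{eq:dec}
af=\bar f(y)\chi q/\eps+af',
\end{equation}
with $\|\bar f\|_{L^2(\Gamma)}\le C\|f\|$ and $\|\bar f\|_{H^1(\Gamma)}+\eps^{-1}\|f'\|\le\Theta\,Y(f)$.
\end{lemma}

\begin{proof}
We first construct a positive approximate ground state. Let $e=-\eps\chi\pa_r\lambda$, so that $e=\chi|\Lambda'|+O(\Theta\eps)$. Differentiating $\lambda=J_\eps*(\rho_A-\frac12)+\eps M_A$ gives $\nabla\lambda=\K\nabla\lambda+\eps\nabla M_A$. Take the scalar product with $-\eps\nu(x)$. For $|x-x'|\le\eps$ we have $\nu(x)\cdot\nu(x')=1+O(\eps^2)$, and the tangential part of $\nabla\lambda$ is $O(\Theta\eps)$. Also $e=O(\Theta\eps^2)$ for $|r|\ge r_0/4$. Therefore
\[
|e-\K e|\le\tau\quad\text{on }\T^n,\qquad\text{for some }\tau=\Theta\eps^2 .
\]
On $\mathcal C$ we have $e\ge c$. Hence the negative part of $e$ satisfies $e_-\le\K e_-+\tau\le2\vartheta\sup e_-+\tau$, and so $e\ge-2\tau$. The function $\hat e=e+4\tau1_{\mathcal C^c}$ is then positive. It satisfies $|\hat e-\K\hat e|\le6\tau$ everywhere and $\hat e\ge\K\hat e$ outside $\mathcal C$.

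For $f=\hat eg$ we have the identity
\begin{equation}\label{eq:gs}
\eps^2Q(f)=\int ag^2\hat e\,(\hat e-\K\hat e)+\mathcal D(g),
\end{equation}
where
\[
\mathcal D(g)=\frac12\iint\eps J_\eps(x-x')\,(a\hat e)(x)\,(a\hat e)(x')\,|g(x)-g(x')|^2 .
\]
The first term in \eqref{eq:gs} is at least $-C\tau\|f\|^2$. With $\Theta_0=C\tau\eps^{-2}+1$ we get $Y(f)^2\ge\|f\|^2+\eps^{-2}\mathcal D(g)$.

Let $\bar f(y)$ be the average of $g$ over $\mathcal C$ with respect to the measure $\phi(|y-y'|/(\eps z_0))\,a(x')\,dx'$. Here $y'$ is the projection of $x'$, and $\phi\ge0$ is smooth, supported in $[0,1)$ and equal to $1$ near $0$. If $x,x'\in\mathcal C$ and $|y-y'|\le2\eps z_0$, then $\eps J_\eps(x-x')\ge c\eps^{1-n}$. By \eqref{eq:K} and Jensen's inequality, $\|\bar f\|_{L^2}\le C\|f\|$ and
\begin{equation}\label{eq:core}
\int_{\mathcal C}a|g-\bar f|^2+\eps^2\int_\Gamma|\nabla\bar f|^2\le C\mathcal D(g)\le C\eps^2Y(f)^2 .
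\end{equation}

It remains to estimate $f''=f-\chi\bar f\hat e$ outside $\mathcal C$. Since $\int a\,dr\le C$, we have $\mathcal D(\chi\bar f)\le C\eps^2\|\bar f\|_{H^1}^2$, and \eqref{eq:gs} gives $Y(\chi\bar f\hat e)\le\Theta\|\bar f\|_{H^1}$. As $Y$ is a norm, $Y(f'')\le\Theta Y(f)$. By Schur's test and \eqref{eq:K}, the operator $\K$ has norm at most $C$, and $1_{\mathcal C^c}\K1_{\mathcal C^c}$ has norm at most $2\vartheta$. Hence
\[
\tfrac12\|f''\|^2\le\eps^2Q(f'')+C\|f''1_{\mathcal C}\|^2\le\Theta\eps^2Y(f)^2,
\]
where we used \eqref{eq:core}. Finally $\chi a\hat e=\chi q/\eps+O(\Theta\eps a)$, and \eqref{eq:dec} follows.
\end{proof}

\subsection{The adjoint equation}
By \eqref{eq:form}, the adjoint of $L$ with respect to Lebesgue measure is
\begin{equation}\label{eq:adj}
L^*\psi=\eps^{-2}(f-\K f)-B\cdot\nabla\psi,
\end{equation}
where
\[
f=a^{-1}\div(a\nabla\psi),\qquad B=\eps^{-1}\beta(1-2\rho_A)\nabla M_A .
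\]
Let $\psi$ be a smooth solution of $\pa_t\psi+L^*\psi=0$ on $[0,t_1]$. We set $\E=\int a|\nabla\psi|^2$ and $Y=Y(f)$.

\begin{lemma}\label{lem:energy}
There is $\Theta_1=\eps^{-o(1)}$ such that $-\E'+Y^2\le\Theta_1\E$.
\end{lemma}

\begin{proof}
From \eqref{eq:adj},
\begin{equation}\label{eq:Eprime}
\frac12\E'=Q(f)-\int af\,B\cdot\nabla\psi+\frac12\int\pa_ta\,|\nabla\psi|^2 .
\end{equation}
The field $\Xi=\pa_tX\circ X^{-1}$ is bounded in $C^1$, and $|\pa_ta+\Xi\cdot\nabla a|\le\Theta a$. After two integrations by parts, the last term in \eqref{eq:Eprime} equals $-\int af\,\Xi\cdot\nabla\psi+O(\Theta\E)$. It is thus bounded by $\Theta(\|f\|^2+\E)$.

In the second term we insert \eqref{eq:dec}. As $|B|\le\Theta/\eps$, the contribution of $f'$ is at most $\Theta Y\sqrt\E$. For the other contribution we use
\[
\eps^{-2}\beta(1-2\rho_A)q=-\pa_ra_0+O(\Theta a).
\]
Up to an error $\Theta Y\sqrt\E$, we are left with
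\[
I=\int\chi\bar f\,\pa_ra_0\,\nabla M_A\cdot\nabla\psi .
\]
We split the scalar product into its tangential and normal parts. Let $\xi^i=\chi\bar f\sqrt{\det g_r}\,g_r^{il}\pa_lM_A$, where the indices refer to coordinates on $\Gamma$. Since $a_0$ does not depend on $y$, the tangential part is
\[
\iint\pa_ra_0\,\xi^i\pa_i\psi\,dy\,dr=\iint a_0\big(\pa_i\xi^i\,\pa_r\psi-\pa_r\xi^i\,\pa_i\psi\big)\,dy\,dr .
\]
Because $\nabla M_A=\Oo(1)$, this is bounded by $\Theta\|\bar f\|_{H^1}\sqrt\E$.

For the normal part, set $G=\int_0^ra^{-1}\pa_ra_0\,\pa_rM_A\,dr'$. The integrand is $\Oo(\eps^{-1}\zz^{-\infty})$, so $G=\Oo(1)$. The normal part is
\[
\int a\chi\bar f\,\pa_rG\,\pa_r\psi=\int a\nabla(\chi\bar fG)\cdot\nabla\psi+O\big(\Theta\|\bar f\|_{H^1}\sqrt\E\big),
\]
and the integral on the right equals $-\int af\chi\bar fG=O(\Theta\|f\|^2)$. Altogether,
\begin{equation}\label{eq:almost}
-\tfrac12\E'+Y^2\le\Theta\big(\|f\|^2+\E+Y\sqrt\E\big).
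\end{equation}

Finally we multiply \eqref{eq:dec} by $\chi\bar f$ and integrate. Since $af=\div(a\nabla\psi)$,
\[
c\|\bar f\|_{L^2}^2\le C\|\bar f\|_{H^1}\sqrt\E+C\|f'\|\,\|\bar f\|_{L^2}.
\]
Hence $\|f\|^2\le\Theta(Y\sqrt\E+\eps^2Y^2)$. Inserting this in \eqref{eq:almost} and using Young's inequality, we obtain the claim.
\end{proof}

We can now prove the key estimate of the paper.

\begin{proposition}\label{prop:linear}
Let $l=n+2$. If $k$ is large, depending only on $n$, then for every $t_1\le T$
\[
\sup_{t\le t_1}\|\psi(t)\|_{H^l(\T^n)}\le\eps^{-C}\|\psi(t_1)\|_{H^l(\T^n)} .
\]
\end{proposition}

\begin{proof}
We normalize $\|\psi(t_1)\|_{H^l}=1$, so that $\|\psi(t_1)\|_{C^1}\le C$, and set $S=\sup_{t\le t_1}\|\psi(t)\|_{L^\infty}$.

\emph{Step 1: the trace.} Define $\bar\psi$ on $\Gamma$ by requiring
\[
\int_\Gamma\varphi\bar\psi=\int_{\T^n}\varphi(y)\chi\,\frac q\eps\,\psi\qquad\text{for all }\varphi .
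\]
We claim that
\begin{equation}\label{eq:trace}
\|\psi\|+\|\bar\psi\|_{H^1(\Gamma)}\le C\big(\sqrt\E+\|\bar\psi\|_{L^2(\Gamma)}\big).
\end{equation}
By the monotonicity of $a_0$,
\[
a_0(r)|\psi(y,r)-\psi(y,0)|^2\le\Big|r\int_0^ra_0|\pa_r\psi|^2\,dr'\Big| .
\]
Thus the integral of $a|\psi-\psi(\cdot,0)|^2$ over the collar is at most $C\E$. Since $q/\eps\le Ca$ and $\bar q\to1$, it follows that $\|\psi(\cdot,0)\|_{L^2}\le C(\sqrt\E+\|\bar\psi\|_{L^2})$, and the part of $\|\psi\|$ in the collar is bounded in the same way. Outside the collar $a\le4\kappa_\eps$, while $a\ge\kappa_\eps/2$ everywhere. So the remaining part is bounded by the Poincar\'e inequality on $\T^n$. Finally $\|\bar\psi\|_{H^1}\le C(\sqrt\E+\|\psi\|)$, because $q$ does not depend on $y$. This proves \eqref{eq:trace}.

Inserting \eqref{eq:dec} in $\E=-\int af\psi$ and using \eqref{eq:trace}, we obtain
\begin{equation}\label{eq:EY}
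\E\le\Theta_2Y\big(\|\bar\psi\|_{L^2}+\eps\sqrt\E\big),\qquad\Theta_2=\eps^{-o(1)} .
\end{equation}

\emph{Step 2: low frequencies.} Let $R=C_1\Theta_1\Theta_2$, with $C_1$ large. Fix $t_0<t_1$, and let $P$ be the spectral projection of $-\Delta_{\Gamma_{t_0}}$ on $[0,R^2]$. If $P\bar\psi\neq0$, set $\varphi=P\bar\psi/\|P\bar\psi\|_{L^2}$. Each derivative of $\varphi$ is bounded by a power of $R$, so $\varphi=\Oo(1)$. Let $u$ be given by Lemma \ref{lem:linapprox}. As $t_0$ and $\varphi$ may depend on $\eps$ in that lemma, its bounds are uniform in these choices. Since $\frac d{dt}\int u\psi=\int(\pa_tu-Lu)\psi$, at time $t_0$ we get
\[
\|P\bar\psi\|_{L^2}\le\Big|\int u\psi\Big|+\Theta\eps\|\psi\|\le CA+\Theta\eps\|\psi\|,\qquad A:=\eps^{-2}+\eps^{m-C}S .
\]
The last $\Theta$ depends on $R$, but $\Theta\eps\le1/R$ for small $\eps$. Moreover $\|\bar\psi-P\bar\psi\|_{L^2}\le R^{-1}\|\bar\psi\|_{H^1}$. By \eqref{eq:trace} we conclude that
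\[
\|\bar\psi\|_{L^2}\le C\big(R^{-1}\sqrt\E+A\big)\qquad\text{for all }t<t_1 .
\]
Then \eqref{eq:EY} gives $\E\le C\Theta_2^2R^{-2}Y^2+C\Theta_2YA$. By the choice of $R$ and Lemma \ref{lem:energy},
\[
-\E'\le-\tfrac12Y^2+C\Theta_1\Theta_2YA\le\Theta A^2 .
\]
Since $\E(t_1)\le C$, we obtain $\sup_t\sqrt\E\le\Theta A$.

\emph{Step 3: conclusion.} Apart from the term $\eps^{-2}\K f=\eps^{-1}J_\eps*\div(a\nabla\psi)$, the operator $L^*$ is elliptic of second order and has no zeroth order term. The term just mentioned is bounded pointwise by $C\eps^{-n-2}\sqrt\E$. The maximum principle therefore yields
\[
S\le C+\Theta\eps^{-n-2}\big(\eps^{-2}+\eps^{m-C}S\big).
\]
Choosing $m\ge C+n+3$ we get $S\le\eps^{-n-5}$. The principal part of $L^*$ is $\eps^{-2}\Delta$, and its lower order coefficients are bounded by $\eps^{-C}$ together with $l$ derivatives. The $H^l$ energy estimate and interpolation give $-\frac d{dt}\|\psi\|_{H^l}^2\le\eps^{-C}\|\psi\|_{L^2}^2$, which completes the proof.
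\end{proof}

\section{Proof of the main theorems}

\subsection{Stability lemma}

\begin{lemma}\label{lem:stable}
There is $K_1=K_1(n)$ such that the following holds if $k=k(n)$ is large. Let $\rho\in C([0,T];L^2)\cap L^2(0,T;H^1)$ satisfy $|\rho|\le2$ and $\pa_t\rho=\mathcal A(\rho)+\mathsf F$, where
\[
\|\rho(0)-\rho_0^\eps\|_{L^2}+\|\mathsf F\|_{L^2(0,T;H^{-1})}\le\eps^{K_1}.
\]
Then $\sup_{t\le T}\|\rho(t)-\rho_A(t)\|_{L^2}\le\eps$.
\end{lemma}

\begin{proof}
Let $u=\rho-\rho_A$ and $U(t)=\sup_{t'\le t}\|u(t')\|_{L^2}$, and take $k\ge K_1+4$. By \eqref{eq:rhoA},
\[
\pa_tu=Lu+\div\mathsf Q+\mathsf F',
\]
with $\|\mathsf F'\|_{L^2H^{-1}}\le C\eps^{K_1}$ and $\|\mathsf Q\|_{L^1}\le\eps^{-C}\|u\|_{L^2}^2$. We test this equation with solutions of the adjoint equation. As $H^l\subset C^1$, Proposition \ref{prop:linear} gives
\[
\|u(t)\|_{H^{-l}}\le\eps^{-C}\big(\eps^{K_1}+U(t)^2\big).
\]
On the other hand, the nonlinear flux in \eqref{eq:GL} is Lipschitz in $L^2$ on functions bounded by $2$, with constant $\eps^{-C}$. Testing with $u$ and interpolating between $H^1$ and $H^{-l}$, we find
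\[
\frac d{dt}\|u\|_{L^2}^2\le\eps^{-C}\|u\|_{H^{-l}}^2+C\|\mathsf F'\|_{H^{-1}}^2 .
\]
Hence $U\le\eps^{-C_2}(\eps^{K_1}+U^2)$, with $C_2=C_2(n)$. If $K_1=2C_2+2$, the continuity of $U$ implies $U\le2\eps^{K_1-C_2}\le\eps$ on $[0,T]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1} and Theorem \ref{thm:2}}

\begin{proof}[Proof of Theorem \ref{thm:2}]
For any $K\ge K_1$ the claim follows from Lemma \ref{lem:stable} with $\mathsf F=0$, and from \eqref{eq:rhoA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $\phi_\ell$ be a standard even mollifier at scale $\ell$, with $N^{-1}\ll\ell\ll\eps$. For $\xi\in\T^n$ set
\[
\alpha_x(\xi)=N^{-n}\phi_\ell(\xi-x),\qquad\rho^N(\xi)=\sum_x\alpha_x(\xi)\eta_x .
\]
Note that $\sum_x\alpha_x=1+O((N\ell)^{-1})$. We show that $\rho^N$, minus a small martingale, satisfies the assumptions of Lemma \ref{lem:stable} with high probability.

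\emph{Step 1: the generator.} Let $S(\xi)=N^{-n}\sum_yJ_\eps(\xi-y)\eta_y$. For a bond $\mathsf b=\{x,x'\}$ with $x'=x+e_i/N$, the exponential factor in \eqref{eq:gen} is
\[
c_{\mathsf b}(\eta)=1+\frac\beta{2N}(\eta_x-\eta_{x'})\pa_iS(x)+O(\eps^{-C}N^{-2}).
\]
The exchange changes $\rho^N$ by $(\eta_x-\eta_{x'})(\alpha_{x'}-\alpha_x)$. Summation by parts and Taylor's formula give
\[
\eps^2\,\mathbb L\rho^N=\Delta\rho^N-\beta\sum_i\pa_i\Big(\sum_x\alpha_x\frac{(\eta_x-\eta_{x'})^2}2\,\pa_iS(x)\Big)+O(\eps^{-C}N^{-1}\ell^{-3}).
\]
On the support of $\alpha_x$ we have $\pa_iS(x)=\pa_iJ_\eps*\rho^N+O(\ell\eps^{-2})$. Moreover
\[
\sum_x\alpha_x\frac{(\eta_x-\eta_{x'})^2}2=\rho^N(1-\rho^N)-G_i+O((N\ell)^{-1}),
\]
where $G_i=\sum_{x,y}\alpha_x\alpha_y\,\eta_x(\eta_{x'}-\eta_y)$. Therefore
\begin{equation}\label{eq:drift}
\|\mathbb L\rho^N-\mathcal A(\rho^N)\|_{H^{-1}}\le\eps^{-C}\Big(\sum_i\|G_i\|_{L^2}+\ell+N^{-1}\ell^{-3}\Big).
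\end{equation}

\emph{Step 2: the replacement estimate.} We follow the entropy method of \cite{GPV}; see also \cite{KL}. Let $\mu_t$ be the law of $\eta(t)$. For a permutation $\pi$ of the sites, let
\[
\mathfrak d_t(\pi)=\|\sqrt{\mu_t\circ\pi}-\sqrt{\mu_t}\|_{\ell^2},
\]
and identify a pair of sites with its transposition. The entropy of $\mu_0$ relative to the Gibbs measure is at most $C\beta N^n$. By reversibility and the inequality $(s-s')\log(s/s')\ge4(\sqrt s-\sqrt{s'})^2$,
\[
\int_0^T\sum_{\mathsf b}\sum_\eta\Big(\sqrt{(\mu_tc_{\mathsf b})(\eta^{\mathsf b})}-\sqrt{(\mu_tc_{\mathsf b})(\eta)}\Big)^2dt\le C\beta\eps^2N^{n-2}.
\]
Since $c_{\mathsf b}=1+O(\beta/(\eps N))$, it follows that
\begin{equation}\label{eq:dir}
\int_0^TN^{-n}\sum_{\mathsf b}\mathfrak d_t(\mathsf b)^2\,dt\le C\beta^2\eps^{-2}N^{-2}.
\end{equation}
The function $\mathfrak d_t$ is subadditive under composition. The transposition of two sites at distance at most $3\ell$ is a product of at most $CN\ell$ transpositions of bonds, which we choose in a translation invariant way. By \eqref{eq:dir} and the Cauchy--Schwarz inequality,
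\begin{equation}\label{eq:move}
\int_0^TN^{-n}\sum_x\mathfrak d_t(\{x,x+h\})\,dt\le C\beta\eps^{-1}\ell\qquad\text{for }|h|\le3\ell .
\end{equation}
If $|g|\le1$ and $g\circ\pi=-g$, then $|\mathbb E\,g(\eta(t))|\le\mathfrak d_t(\pi)$. We expand $G_i^2$ as a sum over $x,y,\tilde x,\tilde y$. The terms in which the six sites $x,x',y,\tilde x,\tilde x',\tilde y$ are not distinct have total weight $O((N\ell)^{-1})$. Every other term is odd under the transposition of $x'$ and $y$. Since $\int\alpha_x\alpha_y\,d\xi=N^{-2n}(\phi_\ell*\phi_\ell)(x-y)$, we deduce from \eqref{eq:move} that
\begin{equation}\label{eq:G}
\mathbb E\int_0^T\|G_i\|_{L^2}^2\,dt\le C\big((N\ell)^{-1}+\beta\eps^{-1}\ell\big).
\end{equation}

\emph{Step 3: conclusion.} The process $\mathcal M(t)=\rho^N(t)-\rho^N(0)-\int_0^t\mathbb L\rho^N$ is a martingale in $H^l$. Its jumps have norm at most $CN^{-n-1}\ell^{-l-1-n/2}$, and their total rate is at most $C\eps^{-2}N^{n+2}$. By Doob's inequality,
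\[
\mathbb E\sup_{t\le T}\|\mathcal M(t)\|_{H^l}^2\le C\eps^{-2}N^{-n}\ell^{-2l-2-n}.
\]
By independence,
\[
\mathbb E\|\rho^N(0)-\rho_0^\eps\|_{L^2}\le\eps^{-C}\big(\ell+(N\ell)^{-1}\big).
\]
The function $\rho=\rho^N-\mathcal M$ is continuous in time and satisfies $\pa_t\rho=\mathbb L\rho^N$. When $\|\mathcal M\|_{C^1}$ is small, we have $|\rho|\le2$ and $\|\mathcal A(\rho^N)-\mathcal A(\rho)\|_{H^{-1}}\le\eps^{-C}\|\mathcal M\|_{H^1}$.

We take $\ell=\eps^{K_2}$ with $K_2=K_2(n)$ large, and then $K=K(n)\ge K_1$ large with respect to $K_2$. By \eqref{eq:drift}, \eqref{eq:G} and Markov's inequality, $\rho$ satisfies the assumptions of Lemma \ref{lem:stable} with probability tending to one. In view of \eqref{eq:rhoA},
\[
\sup_{t\le T}\|\rho^N(t)-1_{E_t}\|_{L^1}\to0\qquad\text{in probability}.
\]
Finally $|\eta_x-1_{E_t}(x)|=(\eta_x-1_{E_t}(x))(1-2\cdot1_{E_t}(x))$, and mollification changes $1_{E_t}$ only within distance $\ell$ of $\pa E_t$. Hence the fraction of sites at which $\eta_x(t)\ne1_{E_t}(x)$ is at most $\|\rho^N(t)-1_{E_t}\|_{L^1}+C\ell$. This proves the theorem.
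\end{proof}

\end{document}
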